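\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\A}{\mathsf a}
\newcommand{\En}{\mathsf e}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Two weight inequality on arbitrary interfaces]{A Two Weight Inequality for Odd Singular Integrals on Arbitrary Interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega^+$ and $\Omega^-$ be any two disjoint domains in $\R^d$, with harmonic measures $\omega^+$ and $\omega^-$. We prove that every smooth odd Calder\'on--Zygmund convolution operator of dimension $d-1$ satisfies
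\[
\|T(f\omega^+)\|_{L^2(\omega^-)}\le CR^{1-d}\|f\|_{L^2(\omega^+)},
\]
where $R$ is the smaller of the distances from the poles to their boundaries, and $C$ does not depend on the domains. The same bound holds for the variation of the smooth truncations. The measures may be mutually singular, and no regularity, doubling or testing condition is assumed. The kernel has to be odd, and the exponent has to be $2$. The proof combines a geometric Energy Condition, which is sufficient for the two weight inequality for general measures, with the stability of the Alt--Caffarelli--Friedman monotonicity formula.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We show that the harmonic measures on the two sides of an arbitrary interface satisfy the two weight inequality for all odd singular integrals.

Let $1\le n\le d$ be integers. An \emph{odd kernel of dimension $n$} is an odd function $K\in C^\infty(\R^d\setminus\{0\})$ with
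\begin{equation}\label{e.K}
|\nabla^jK(x)|\le C_j|x|^{-n-j},\qquad j\ge0.
\end{equation}
Fix a smooth nondecreasing $\zeta$, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$, and put
\[
K_\delta(x)=K(x)\zeta(|x|/\delta),\qquad T_\delta(f\sigma)=K_\delta*(f\sigma).
\]
A \emph{weight} is a positive Radon measure. The two weight inequality for weights $\sigma,\omega$ is
\begin{equation}\label{e.two}
\sup_{\delta>0}\|T_\delta(f\sigma)\|_{L^2(\omega)}\le C\|f\|_{L^2(\sigma)}.
\end{equation}

For the Hilbert transform, Lacey, Sawyer and Uriarte-Tuero \cite{LSU} introduced energy and, under an Energy Hypothesis, characterized \eqref{e.two} by $A_2$ and testing conditions. The side conditions were removed in \cite{LSSU,L,Hy}. Testing characterizations for the classical Riesz transforms have recently been given by Li, Shen, Volberg and Wick \cite{LSVW} and, in $L^p$, by Li, Sawyer, Shen and Wick \cite{LSSW}.

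Which weights pass the tests? A testing condition is itself an estimate for a singular integral. With one weight the answer is geometric. Odd kernels are bounded on Lipschitz graphs \cite{CMM}, and an Ahlfors regular measure makes all of them bounded exactly when it is uniformly rectifiable \cite{DS}. For two mutually singular weights much less is understood. The Cantor example of \cite{LSU}, for instance, is tuned to a single operator: one weight is placed at the zeros of the Hilbert transform of the other.

Potential theory supplies natural candidates. For a ball $B$ of radius $r$ put
\[
\A(B)=r^{-n}\big(\sigma(B)\omega(B)\big)^{1/2}.
\]
If $n=d-1$ and $\sigma,\omega$ are the harmonic measures of disjoint domains, then $\sup_B\A(B)<\infty$. This is Beurling's inequality in the plane, and in general it follows from the Alt--Caffarelli--Friedman formula \cite{ACF,KPT}. It is precisely the two weight $A_2$ condition, which by itself is far from sufficient for \eqref{e.two}. Our main theorem says that for these pairs the full inequality always holds. We state it for the variation
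\[
\V(f\sigma)=\sup_{\delta_0>\dots>\delta_m>0}
\Big(\sum_{i=1}^m|T_{\delta_i}(f\sigma)-T_{\delta_{i-1}}(f\sigma)|^3\Big)^{1/3},
\]
which dominates $\sup_\delta|T_\delta(f\sigma)|$ when $f\sigma$ is finite. We write $\V^r$ if the supremum is restricted to $\delta_0\le r$. Implied constants depend only on $d$, $\zeta$ and finitely many of the $C_j$.

\begin{theorem}\label{t.main}
Let $d\ge2$, and let $K$ be an odd kernel of dimension $d-1$. Let $\Omega^\pm\subset\R^d$ be disjoint connected open sets, let $\omega^\pm$ be their harmonic measures on $\R^d$ with poles $p^\pm\in\Omega^\pm$, and let $R=\min_\pm\dist(p^\pm,\partial\Omega^\pm)$. Then
\[
\|\V(f\omega^+)\|_{L^2(\omega^-)}\lesssim R^{1-d}\|f\|_{L^2(\omega^+)}.
\]
In particular $\lim_{\delta\to0}T_\delta(f\omega^+)$ exists $\omega^-$-almost everywhere and in $L^2(\omega^-)$.
\end{theorem}

Thus the Coifman--McIntosh--Meyer theorem has a form valid on every Jordan curve, and on every interface in $\R^d$, with a constant independent of the geometry. The interface may be a snowflake, for which $\omega^+\perp\omega^-$ \cite{BCGJ}, or it may have positive volume. In \S\ref{s.examples} we show that a homogeneous kernel with this property must be odd, that the analogue in $L^p$ fails for each $p\ne2$, and that the one weight inequality for $\omega^+$ fails. We also give consequences for conformal maps and for the measure $(\omega^+\omega^-)^{1/2}$.

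Theorem \ref{t.main} is deduced from a local statement.

\begin{theorem}\label{t.sub}
Let $d$ and $K$ be as above. Let $u,v\ge0$ be bounded, continuous and subharmonic in $B(0,2)$, with $uv=0$. Let $\sigma,\omega$ be the restrictions of $\Delta u,\Delta v$ to $B(0,1)$. Then
\[
\|\V(f\sigma)\|_{L^2(\omega)}\lesssim(\|u\|_\infty\|v\|_\infty)^{1/2}\|f\|_{L^2(\sigma)}.
\]
\end{theorem}

\subsection{A geometric condition}
Behind both theorems is a sufficient condition for \eqref{e.two} which applies to general weights and does not mention the operator. Write $\lambda_L$ for Lebesgue measure on an affine $n$-plane $L$. The constant $\eps_0=\eps_0(d)>0$ below is fixed in \S\ref{s.energy}.

\begin{definition}\label{d.flat}
The pair $(\sigma,\omega)$ is \emph{$\eps$-flat} on a ball $B$ of radius $r$, with plane $L$ and densities $\alpha,\beta>0$, if both $\mu=\sigma/\alpha$ and $\mu=\omega/\beta$ satisfy
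\begin{gather}
\Big|\int\phi\,d(\mu-\lambda_L)\Big|\le\eps r^{n+2}\|\nabla^2\phi\|_\infty,\qquad\phi\in C^2_c(B),\label{e.F1}\\
\int_B\dist(x,L)^2\,d\mu\le\eps^2r^{n+2}.\label{e.F2}
\end{gather}
The \emph{energy} of $B$ is
\[
\En(B)=\min\big\{\A(B),\ \inf\eps^2(\alpha\beta)^{1/2}\big\}.
\]
The infimum is over all $0<\eps\le\eps_0$ and $L,\alpha,\beta$ such that $L$ meets $\frac32B$ and the pair is $\eps$-flat on $4B$.
\end{definition}

So $\En(B)$ is roughly the $A_2$ ratio multiplied by the \emph{square} of the distance to a flat pair. Let $\mathcal B_k$ be the family of balls $B(z,4d\,2^k)$, $z\in2^k\mathbb Z^d$, and write $\ell(B)=2^k$ for $B\in\mathcal B_k$. With $0/0=0$, put
\[
[f]^\sigma_B=\max_{B'\in\{B,2B\}}\sigma(B')^{-1/2}\int_{B'}|f|\,d\sigma .
\]

\begin{theorem}\label{t.geom}
Let $1\le n\le d$, let $K$ be an odd kernel of dimension $n$, and let $\sigma,\omega$ be weights. Fix a Borel set $F$ and $k_0\in\mathbb Z$, and let $\mathcal B$ consist of the balls of $\bigcup_{k\le k_0}\mathcal B_k$ that meet $F$. Assume that $\A(2B)\le\mathcal A$ for $B\in\mathcal B$. Assume also the \emph{Energy Condition}
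\begin{equation}\label{e.E}
\sum_{B\in\mathcal B}\En(B)\big([f]^\mu_B\big)^2\le\mathcal E\|f\|_{L^2(\mu)}^2,
\qquad\mu\in\{\sigma,\omega\},
\end{equation}
for all $f$ vanishing off $F$. Then, for all such $f$,
\[
\|\mathbf 1_F\V^{2^{k_0}}(f\sigma)\|_{L^2(\omega)}\lesssim(\mathcal A+\mathcal E)\|f\|_{L^2(\sigma)}.
\]
\end{theorem}

Condition \eqref{e.E} is a pair of Carleson embedding inequalities. By Cauchy--Schwarz it follows from
\begin{equation}\label{e.Ept}
\sum_{B\in\mathcal B}\En(B)\mathbf 1_{2B}\le\mathcal E\quad\text{on }F,
\end{equation}
and this is what we verify for subharmonic pairs. The condition is not necessary for a given operator; the example of \cite{LSU} violates it.

The closest earlier results are of three kinds. First, \eqref{e.F1} and \eqref{e.F2} are variants of Tolsa's $\alpha$-numbers and of the $\beta$-numbers of Jones and David--Semmes, which give one weight criteria \cite{DS,To,GS}. Second, Azzam, Mourgoglou, Tolsa and Volberg \cite{AMT,AMTV} use one weight estimates for the Riesz transform, together with the monotonicity formula, to prove rectifiability where $\omega^+$ and $\omega^-$ are mutually absolutely continuous. Third, for simply connected planar domains and the particular kernel $1/z$, the norm inequality belongs to the circle of the exponentiated Grunsky inequalities (see \cite{Po}), and we claim no novelty for that case. We rely in an essential way on the stability theorem of Allen, Kriventsov and Neumayer \cite{AKN}, quoted as Theorem \ref{t.AKN}, which they applied to rectifiability in \cite{AKN2}.

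The main difficulty is this. With one weight, antisymmetry makes the mean of $T1$ vanish at each scale. With two weights that mean appears to have size $\eps$, whereas the monotonicity formula only controls the sum of $\eps^2$ over the scales. In \S\ref{s.decomp} we cut the kernel into local pieces whose means are $O(\eps^2)$. This is proved in the Energy Lemma of \S\ref{s.energy}. The pieces are summed by an orthogonality lemma that holds for every measure. No $T1$ theorem is used.

\section{The $A_2$ and Energy Conditions for Subharmonic Pairs}

In this section $n=d-1\ge1$. The functions $u,v\ge0$ are smooth and subharmonic, with disjoint supports, and $\sigma=\Delta u$, $\omega=\Delta v$. Our goal is the following.

\begin{proposition}\label{p.pack}
Suppose that $u,v$ are defined and bounded by $1$ in $B(0,\frac32)$. Let $F=B(0,1)$. For some $k_0=k_0(d)$, we have $\A(2B)\lesssim1$ for $B\in\mathcal B$, and \eqref{e.Ept} holds with $\mathcal E\lesssim1$.
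\end{proposition}

\subsection{The monotonicity formula and the $A_2$ condition}
Take the center of the balls $B_r$ to be the origin, and put
\[
I_u(r)=\int_{B_r}\frac{|\nabla u|^2}{|x|^{d-2}},\qquad
P_u(r)=\int_{B_r}\frac{u\,\Delta u}{|x|^{d-2}},\qquad
J(r)=r^{-4}I_u(r)I_v(r).
\]
The function $J$ is nondecreasing \cite{ACF}, and $I_u(r)\lesssim r^{-d}\int_{B_{2r}}u^2$; see \cite{CS}. Testing $\Delta u$ against a cutoff gives $\sigma(B_r)\lesssim r^{d-2}I_u(2r)^{1/2}$. Therefore
\begin{equation}\label{e.A2}
\A(B_r)\lesssim J(2r)^{1/4}.
\end{equation}

We need the remainder terms in the proof of monotonicity. Suppose $J(r)>0$. Let $S$ be the unit sphere, let $\Lambda_u$ be the Rayleigh quotient of $u(r\,\cdot)$ on $S$, and define $\gamma_u\ge0$ by $\gamma_u(\gamma_u+d-2)=\Lambda_u$. In the next two displays functions are evaluated at $r\theta$, $\theta\in S$. Green's formula for $u^2$ gives
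\[
I_u+P_u\le\int_S\big(u\,r\partial_ru+\tfrac{d-2}2u^2\big).
\]
With $D_u=\int_S(r\partial_ru-\gamma_uu)^2$ we also have
\[
rI_u'=\int_S\big((r\partial_ru)^2+\Lambda_uu^2\big)
=D_u+2\gamma_u\int_S\big(u\,r\partial_ru+\tfrac{d-2}2u^2\big).
\]
Hence $\eta(r)=rJ'(r)/J(r)$ satisfies
\begin{equation}\label{e.eta}
\eta\ge2(\gamma_u+\gamma_v-2)+\frac{D_u+2\gamma_uP_u}{I_u}+\frac{D_v+2\gamma_vP_v}{I_v}.
\end{equation}
The first term is nonnegative by the Friedland--Hayman inequality \cite{FH}.

\begin{theorem}[{\cite[Theorem 1.3]{AKN}}]\label{t.AKN}
Let $u,v\in H^1(B_2)$ be continuous, nonnegative and subharmonic, with $uv=0$. Let $0<\rho\le\frac12$ and $J(\rho)>0$. There are $\alpha,\beta>0$ and a unit vector $\nu$ such that
\begin{multline*}
\int_{B_1\setminus B_\rho}\big(u-\alpha(x\cdot\nu)_+\big)^2+\big(v-\beta(x\cdot\nu)_-\big)^2\\
\le C(d)\log\frac{J(1)}{J(\rho)}\int_{B_1}(u^2+v^2).
\end{multline*}
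\end{theorem}

\subsection{Flatness on an annulus}
Theorem \ref{t.AKN} will give \eqref{e.F1}. Used directly, it gives \eqref{e.F2} only with $\eps$ in place of $\eps^2$. To recover the square we first upgrade it to an $H^1$ estimate for $u/\alpha-v/\beta$.

\begin{lemma}\label{l.ann}
There is $t_*=t_*(d)\in(0,1)$ with the following property. Suppose that $u,v$ are defined in $B_4$, that $J(\frac14)>0$, and that $t=\log\big(J(2)/J(\frac14)\big)\le t_*$. Then there are $\alpha,\beta,\nu$ such that
\begin{gather}
\sup_{B_1}(u/\alpha+v/\beta)\lesssim1,\qquad\alpha\beta\lesssim J(2)^{1/2},\label{e.a1}\\
\int_{B_1\setminus B_{1/4}}(u/\alpha-v/\beta-x\cdot\nu)^2\lesssim t,\label{e.a2}\\
\int_{3/8\le|x|\le3/4}(x\cdot\nu)^2\,d(\sigma/\alpha+\omega/\beta)\lesssim t.\label{e.a3}
\end{gather}
\end{lemma}

\begin{proof}
Normalize $I_u(2)=I_v(2)=1$. Both functions are nondecreasing and their product is $\gtrsim1$ at $r=\frac14$, so $I_u\approx I_v\approx1$ on $[\frac14,2]$. Also $\int_{1/4}^2\eta\,dr/r=t$.

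Choose $r\in(1,2)$ with $\eta(r)\le1$. By \eqref{e.eta}, $\gamma_v\le3$ there. By the Faber--Krahn inequality, $v$ is positive, and so $u$ vanishes, on a fixed fraction of $\partial B_r$. The Poincar\'e inequality gives $\|u\|_{L^2(B_2)}\lesssim1$, and therefore $\sup_{B_1}u\lesssim1$. In the other direction, $1\lesssim I_u(\frac14)\lesssim\int_{B_1\setminus B_{1/4}}u^2$, since the spherical means of $u^2$ increase. The same holds for $v$. Apply Theorem \ref{t.AKN} with $\rho=\frac14$. For small $t_*$ we get $\alpha\approx\beta\approx1$, and \eqref{e.a1} and \eqref{e.a2} follow.

Now divide $u$ by $\alpha$ and $v$ by $\beta$, and put $\xi=u-v-x\cdot\nu$. Fix $r\in(\frac14,1)$, and define on $S$
\[
U(\theta)=\frac{u(r\theta)}r,\quad W(\theta)=\frac{v(r\theta)}r,\quad l(\theta)=\theta\cdot\nu,\quad X=U-W-l.
\]
Put $s=\|X\|_{L^2(S)}$ and $G=\|X\|_{H^1(S)}$. By \eqref{e.a2}, $\int_{1/4}^1s^2\,dr\lesssim t$. We claim that
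\begin{equation}\label{e.H1}
\int_S|\nabla\xi(r\theta)|^2\,d\theta\lesssim\eta+s^2.
\end{equation}
The left side is always $\lesssim1+\eta$, because $rI_u'/I_u+rI_v'/I_v=4+\eta$. So we may assume that $\eta+s^2$ is small.

Since $U=(l+X)_+$, we have $|U-l_+|\le|X|$, and likewise $|W-l_-|\le|X|$. Thus $\int U^2$ and $\int W^2$ both equal $H+O(s)$, where $H=\int l_+^2$. On the sphere, $\Delta l_++nl_+$ is the surface measure of the equator $\{l=0\}$. Consequently
\begin{align*}
\int_S|\nabla U|^2&\ge2\int_S\nabla U\cdot\nabla l_+-\int_S|\nabla l_+|^2\\
&=n\int_SU^2-n\int_S(U-l_+)^2-2\int_{\{l=0\}}U.
\end{align*}
On the equator $U\le|X|$, so the trace inequality bounds the last integral by $C(sG)^{1/2}$. It follows that $\Lambda_u\ge n-C(sG)^{1/2}$. Put $a=\gamma_u-1$ and $b=\gamma_v-1$. As $\gamma_u\ge\min(1,\Lambda_u/n)$, we get $a\ge-C(sG)^{1/2}$, and the same for $b$. By \eqref{e.eta}, $a+b\le\eta/2$. Therefore
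\begin{equation}\label{e.ab}
a^2+b^2\lesssim\eta+sG.
\end{equation}
The function $l$ is in the kernel of the form $\int_S(|\nabla\cdot|^2-n|\cdot|^2)$, and $\Lambda_u-n=a(a+d)$. Hence
\begin{align*}
\int_S\big(|\nabla X|^2-nX^2\big)&=a(a+d)\int_SU^2+b(b+d)\int_SW^2\\
&\le dH(a+b)+C(a^2+b^2+s^2)\lesssim\eta+sG.
\end{align*}
This gives $G^2\lesssim\eta+s^2$, which is the tangential part of \eqref{e.H1}. By \eqref{e.eta}, $D_u+D_v\lesssim\eta$. So $\partial_r\xi$ differs from $aU-bW+X$ by $O(\eta^{1/2})$ in $L^2(S)$, and \eqref{e.ab} gives the radial part.

Integrating \eqref{e.H1} yields $\int_{B_1\setminus B_{1/4}}|\nabla\xi|^2\lesssim t$. Next choose $r\in(\frac78,1)$ with $\eta+s^2\lesssim t$. There $\gamma_u\ge\frac12$ by \eqref{e.ab}, and \eqref{e.eta} gives
\[
\int_{B_{7/8}}u^2\,d\sigma\lesssim P_u(r)\lesssim t.
\]
Let $\phi$ be a cutoff supported in $\{\frac14<|x|<\frac78\}$ and equal to $1$ on the annulus in \eqref{e.a3}. Since $|\nabla u|\le1+|\nabla\xi|$ and $|\xi|\lesssim1$,
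\[
\int\phi^2\xi^2\,d\sigma=-\int\nabla u\cdot\nabla(\phi^2\xi^2)
\lesssim\int_{B_1\setminus B_{1/4}}(\xi^2+|\nabla\xi|^2)\lesssim t.
\]
On the support of $\sigma$ we have $x\cdot\nu=u-\xi$. This proves \eqref{e.a3} for $\sigma$, and $\omega$ is treated symmetrically.
\end{proof}

\subsection{Flatness on a ball}
For $m\ge0$ let
\[
t_m(r)=\min\Big\{1,\log\frac{J(2^{1-m}r)}{J(2^{-2-m}r)}\Big\},\qquad
\eps(r)^2=\sum_{m\ge0}2^{-m}t_m(r),
\]
where $t_m(r)=1$ if the denominator vanishes. This happens for all large $m$, as the supports are disjoint.

\begin{lemma}\label{l.ball}
Suppose that $t_*$ is small enough, that $u,v$ are defined in $B_{4r}$, and that $\eps(r)^2\le t_*$. Then $(\sigma,\omega)$ is $C\eps(r)$-flat on $B_{r/2}$, with densities satisfying $\alpha\beta\lesssim J(2r)^{1/2}$.
\end{lemma}

\begin{proof}
Let $r=1$ and $\eps=\eps(1)$. Let $M\ge1$ be the first index with $t_M>t_*$. For $m<M$, apply Lemma \ref{l.ann} to $2^mu(2^{-m}\cdot)$ and $2^mv(2^{-m}\cdot)$, obtaining $\alpha_m,\beta_m,\nu_m$. Consecutive annuli in \eqref{e.a2} overlap. Comparing positive parts on the overlap gives, for $m+1<M$,
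\[
|\alpha_m\nu_m-\alpha_{m+1}\nu_{m+1}|\lesssim\alpha_mt_m^{1/2}+\alpha_{m+1}t_{m+1}^{1/2}.
\]
Put $q=1.01$. For small $t_*$ we get $\alpha_m\le q^m\alpha_0$. Since $t_m\le2^m\eps^2$, we also get
\[
|\nu_m-\nu_0|\lesssim2^{m/2}\eps,\qquad
|\alpha_m\nu_m-\alpha_0\nu_0|\lesssim q^m2^{m/2}\eps\,\alpha_0.
\]
Let $A_m=\{\frac38\le2^m|x|\le\frac34\}$. By \eqref{e.a1}, $\sigma(B(0,\frac342^{-m}))\lesssim\alpha_m2^{-mn}$. So \eqref{e.a2} and \eqref{e.a3} give
\begin{align*}
\int_{A_m}|u/\alpha_0-(x\cdot\nu_0)_+|&\lesssim2^{-m(d+1)}q^m2^{m/2}\eps,\\
\int_{A_m}(x\cdot\nu_0)^2\,d\sigma/\alpha_0&\lesssim2^{-m(d+1)}q^m2^m\eps^2.
\end{align*}
Over the remaining ball $B(0,\frac342^{-M})$, both integrals are $\lesssim2^{-M(d+1)}q^M$, by \eqref{e.a1} at the index $M-1$. This is $\lesssim\eps^2$, because $\eps^2\ge2^{-M}t_*$.

Let $L=\nu_0^\perp$. Summing the second estimate gives \eqref{e.F2}. Summing the first gives \eqref{e.F1}, since $\Delta(x\cdot\nu_0)_+=\lambda_L$. The proof for $\omega/\beta_0$ is the same.
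\end{proof}

\subsection{The Energy Condition}

\begin{proof}[Proof of Proposition \ref{p.pack}]
Fix $k_1$ with $2^{k_1}\ge48d$, and let $k_0=-k_1-5$. Then $2B\subset B(0,\frac54)$ for $B\in\mathcal B$. Fix $x\in B(0,\frac54)$, center $J$ at $x$, and put $j=J^{1/4}$. Note that $j(\frac1{16})\lesssim1$.

Suppose that $B\in\mathcal B$ and $x\in2B$. With $r=2^{k_1}\ell(B)\le\frac1{32}$ we have $4B\subset B(x,r/2)$. By \eqref{e.A2}, $\A(B)+\A(2B)\lesssim j(2r)$, which proves the first assertion. We claim that
\begin{equation}\label{e.eB}
\En(B)\lesssim j(2r)\eps(r)^2.
\end{equation}
This is clear if $\eps(r)$ exceeds a small constant. Otherwise Lemma \ref{l.ball} shows that the pair is $C\eps(r)$-flat on $4B$, with $C\eps(r)\le\eps_0$. If the plane meets $\frac32B$, then \eqref{e.eB} holds by definition. If it does not, \eqref{e.F2} gives $\sigma(B)\lesssim\alpha\eps(r)^2r^n$ and $\omega(B)\lesssim\beta\eps(r)^2r^n$, so that $\A(B)$ itself obeys the bound.

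Since $j$ is nondecreasing and $\min(1,4\log z)\lesssim1-1/z$ for $z\ge1$,
\[
j(2r)t_m(r)\lesssim j(2r)-j(2^{-2-m}r).
\]
The sum of the right side over dyadic $r\le\frac1{32}$ is at most $(m+3)j(\frac1{16})$. Multiply by $2^{-m}$ and sum in $m$. Each generation has boundedly many balls with $x\in2B$, so \eqref{e.Ept} follows from \eqref{e.eB}.
\end{proof}

\section{Grids, Atoms, Orthogonality}

From here until the end of \S\ref{s.geomproof}, $1\le n\le d$ and the weights are arbitrary. We may take all functions and kernels to be real. In place of Haar functions we use functions with a pointwise gradient in the sense of Haj{\l}asz \cite{Ha}.

\begin{definition}
Let $\mu$ be a weight and $B\in\mathcal B_k$. A Borel function $h$ with $\int h\,d\mu=0$ is a \emph{$\mu$-atom on $B$} if there is $g\ge0$, vanishing off $2B$, such that $\|g\|_{L^2(\mu)}\le1$, $|h|\le g$, and
\[
|h(x)-h(x')|\le2^{-k}|x-x'|\big(g(x)+g(x')\big),\qquad x,x'\in\R^d.
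\]
\end{definition}

\begin{lemma}\label{l.atoms}
Let $h_B$ be $\mu$-atoms, and let finitely many of the numbers $c_B$ be nonzero. Put $H_k=\sum_{B\in\mathcal B_k}c_Bh_B$ and $S_k=\sum_{i>k}H_i$. Then both $S=\sum_kH_k$ and the $3$-variation of the sequence $(S_k)$ have $L^2(\mu)$ norm $\lesssim(\sum c_B^2)^{1/2}$.
\end{lemma}

\begin{proof}
Take a random dyadic grid as in \cite{NTV}, so that the position of each generation is uniformly distributed. Let $E_k$ be the $\mu$-conditional expectation on its cubes of side $2^k$. Norms are taken in $L^2$ of the product of $\mu$ with the law of the grid. Put $c_i^2=\sum_{B\in\mathcal B_i}c_B^2$. The balls $2B$ of one generation have bounded overlap, so $\|H_i\|\lesssim c_i$.

If $k<i$, averaging the pointwise gradient inequality over pairs of points in each cube gives $\|H_i-E_kH_i\|\lesssim2^{k-i}c_i$. If $k\ge i$ and $B\in\mathcal B_i$, then $E_kh_B=0$ unless $2B$ meets two cubes of side $2^k$. That event has probability $\lesssim2^{i-k}$. Since $E_k$ is a contraction, $\|E_kH_i\|\lesssim2^{(i-k)/2}c_i$. By Young's inequality,
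\begin{equation}\label{e.mart}
\sum_k\|S_k-E_kS\|^2\lesssim\sum_ic_i^2.
\end{equation}
In particular $E_kS\to S$ as $k\to-\infty$ and $E_kS\to0$ as $k\to\infty$. The orthogonal martingale differences of $S$ are
\[
E_{k-1}S-E_kS=(E_{k-1}S-S_{k-1})+H_k+(S_k-E_kS),
\]
whence $\|S\|^2\lesssim\sum c_i^2$. L\'epingle's inequality \cite{Le} says that the $3$-variation of $(E_kS)$ has norm $\lesssim\|S\|$. Together with \eqref{e.mart}, this bounds the variation of $(S_k)$.
\end{proof}

Let $o_B(f)=\sup|\int fh\,d\sigma|$, the supremum being over $\sigma$-atoms on $B$. These numbers enlarge the Lipschitz oscillation coefficients of Jaye and Nazarov \cite{JN}. Lemma \ref{l.atoms} and duality give
\begin{equation}\label{e.bessel}
\sum_k\sum_{B\in\mathcal B_k}o_B(f)^2\lesssim\|f\|_{L^2(\sigma)}^2.
\end{equation}

\section{Main Decomposition}\label{s.decomp}

A \emph{bump at scale $2^k$} is a smooth odd function $\psi$, supported in $\{|x|\le2^k\}$, with $|\nabla^j\psi|\lesssim_j2^{-k(n+j)}$.

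\subsection{Decomposition in scale}

\begin{lemma}\label{l.scale}
There are bumps $\psi_k,\vartheta_k$ at scale $2^k$, vanishing near the origin, such that
\begin{gather}
K_{2^{k-1}}-K_{2^k}=\psi_k+\vartheta_{k-1}-\vartheta_k,\label{e.scale}\\
\int_0^\infty\psi_k(\rho\theta)\rho^{n}\,d\rho=\int_0^\infty\psi_k(\rho\theta)\rho^{n-2}\,d\rho=0,\qquad|\theta|=1.\label{e.mom}
\end{gather}
\end{lemma}

\begin{proof}
The dilation $DK(x)=2^nK(2x)$ and its inverse preserve \eqref{e.K}. So $\Pi=(I-2D)(I-\frac12D)$ is invertible on odd kernels, with inverse
\[
-\Big(\sum_{i\ge1}2^{-i}D^{-i}\Big)\Big(\sum_{i\ge0}2^{-i}D^i\Big).
\]
Let $\widetilde K=\Pi^{-1}K$, and put
\[
\psi_k=\Pi(\widetilde K_{2^{k-1}}-\widetilde K_{2^k}),\qquad
\vartheta_k=K_{2^k}-\Pi(\widetilde K_{2^k}).
\]
Both vanish unless $2^{k-4}\le|x|\le2^k$, and \eqref{e.scale} is clear. The operator $D$ multiplies the two integrals in \eqref{e.mom} by $\frac12$ and $2$ respectively, so $\Pi$ annihilates both.
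\end{proof}

\subsection{Decomposition along a plane}
Let $\psi$ be one of the $\psi_k$, rescaled to scale $1$. Let $P$ be an $n$-dimensional subspace, and write $h=h'+\tau$ with $h'\in P$ and $\tau\perp P$.

\begin{lemma}\label{l.plane}
There is a decomposition
\[
\psi=\sum_{i,j}\partial_i\partial_j\Psi^P_{ij}+E^P,\qquad
E^P(h)=\sum_{i,j}\tau_i\tau_jE^P_{ij}(h).
\]
Here $\Psi^P$ is an odd function whose values are symmetric matrices with range in $P$. The functions $\Psi^P$ and $E^P_{ij}$ are supported in $\{|h|\le3\}$ and are smooth in $(h,P)$, with uniform bounds.
\end{lemma}

\begin{proof}
Fix a smooth radial function $\varphi$, supported in the unit ball, with integral $1$ over $n$-dimensional subspaces. Define
\begin{multline*}
\Psi^P_{ij}(h)=\int_0^1(1-t)\int_Pw_iw_j\big[\psi(w+\tau)\varphi(h'-tw)\\
-\varphi(w)\psi(h-tw)\big]\,dw\,dt.
\end{multline*}
This has the stated symmetry, support and smoothness. Taylor's formula reads
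\[
\int_0^1(1-t)(w\cdot\nabla)^2g(h-tw)\,dt=g(h-w)-g(h)+w\cdot\nabla g(h).
\]
Apply it to both terms. The two convolutions over $P$ cancel, and we are left with $E^P(h)=m_0(\tau)\varphi(h')-m_1(\tau)\cdot\nabla\varphi(h')$, where
\[
m_0(\tau)=\int_P\psi(w+\tau)\,dw,\qquad m_1(\tau)=\int_Pw\,\psi(w+\tau)\,dw.
\]
It remains to see that $m_0$ and $m_1$ vanish to second order at $0$. The function $m_1$ is even, and $m_1(0)=0$ by the first condition in \eqref{e.mom}. The function $m_0$ is odd. For unit vectors $\theta\in P$ and $\nu\perp P$, the second condition in \eqref{e.mom} gives
\[
\int_0^\infty\partial_\nu\psi(\rho\theta)\rho^{n-1}d\rho
=\frac d{ds}\Big|_{s=0}\int_0^\infty\psi\big(\rho(\theta\cos s+\nu\sin s)\big)\rho^{n-2}d\rho=0.
\]
Hence $\nabla m_0(0)=0$. Taylor's formula in $\tau$ and a cutoff supported in $\{|\tau|\le2\}$ now produce the $E^P_{ij}$.
\end{proof}

\subsection{Decomposition in space}
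We describe generation $0$; the others are obtained by rescaling. Let $(\chi_B)_{B\in\mathcal B_0}$ be a smooth partition of unity consisting of translates of one function, with $\chi_B$ supported within $\sqrt d$ of the center of $B$. For each $B$ choose an $n$-plane minimizing $\int_{3B}\dist(x,\cdot)^2d\sigma$, and let $P_B$ be the parallel subspace. Put
\begin{align*}
A_B^P(x,y)&=-\sum_{i,j}\partial_{x_i}\partial_{y_j}\Big[\chi_B\Big(\frac{x+y}2\Big)\Psi^P_{ij}(x-y)\Big],\\
k_B(x,y)&=A_B^{P_B}(x,y)+\chi_B\Big(\frac{x+y}2\Big)\Big[\psi(x-y)-\sum_{B'\in\mathcal B_0}A_{B'}^{P_{B'}}(x,y)\Big].
\end{align*}
Each $k_B$ is antisymmetric, supported in $B\times B$, and smooth with uniform bounds. Their sum is $\psi(x-y)$. Thus, in every generation,
\begin{equation}\label{e.TB}
\psi_k*(f\sigma)=\sum_{B\in\mathcal B_k}T_Bf,\qquad T_Bf(x)=\int k_B(x,y)f(y)\,d\sigma(y).
\end{equation}

\section{The Energy Lemma}\label{s.energy}

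\begin{lemma}[Energy Lemma]\label{l.energy}
Let $B\in\mathcal B_k$. Suppose that the pair is $\eps$-flat on $4B$, where $0<\eps\le\eps_0$, with densities $\alpha,\beta$ and a plane $L$ meeting $\frac32B$. Put
\[
\kappa=(\alpha\beta)^{1/2},\qquad M=o_B(f)+\eps[f]^\sigma_B.
\]
Then $\kappa\lesssim\A(2B)$, and $T_Bf=c_Bh_B+s_B$, where $h_B$ is an $\omega$-atom on $B$ and
\begin{equation}\label{e.EL}
|c_B|\lesssim\kappa M,\qquad\int|s_Bg|\,d\omega\lesssim\kappa\eps M[g]^\omega_B\quad\text{for all }g.
\end{equation}
Moreover, for every bump $\vartheta$ at scale $2^k$,
\begin{equation}\label{e.EL2}
\|\chi_B\cdot(\vartheta*(f\sigma))\|_{L^2(\omega)}\lesssim\kappa M.
\end{equation}
\end{lemma}

\begin{proof}
By homogeneity take $k=0$ and $\alpha=\beta=1$. Let $\lambda=\lambda_L$, let $P$ be the subspace parallel to $L$, let $\pi$ be the orthogonal projection on $L$, and put $\tau(x)=x-\pi x$. Below, $\mu$ is either $\sigma$ or $\omega$. Fix a smooth cutoff $b\ge0$ supported in $2B$ and equal to $1$ on $\frac74B$. If $\eps_0$ is small, \eqref{e.F1} gives $\int b\,d\mu\approx\mu(2B)\approx1$. In particular $\A(2B)\gtrsim1$.

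\smallskip\noindent\emph{Neighboring planes.}
Suppose that the supports of $\chi_B$ and $\chi_{B'}$ meet, so that $2B\subset3B'\subset4B$. Let $L'$ be the minimizing plane for $B'$. By minimality and \eqref{e.F2}, the quadratic polynomial $q(x)=\dist(\pi x,L')^2$ satisfies $\int bq\,d\sigma\lesssim\eps^2$. Put $m=\sup_{L\cap2B}q$. Since $q\ge0$ depends only on $\pi x$, we have $\int bq\,d\lambda\gtrsim m$ and $\|\nabla^2(bq)\|_\infty\lesssim m$. So \eqref{e.F1} gives $\int bq\,d\sigma\gtrsim m$ if $\eps_0$ is small. This fixes $\eps_0$. We conclude that $m\lesssim\eps^2$, and hence that the angle between $P_{B'}$ and $P$ is $O(\eps)$.

Replace every plane in the definition of $k_B$ by $P$. Since $\sum_{B'}\chi_{B'}=1$, we have $\sum_{B'}A^P_{B'}=(\psi-E^P)(x-y)$. Therefore
\begin{equation}\label{e.kB}
k_B(x,y)=A^P_B(x,y)+\chi_B\Big(\frac{x+y}2\Big)E^P(x-y)+\eps k'(x,y),
\end{equation}
where $k'$ is supported in $B\times B$ and $\|k'\|_{C^4}\lesssim1$.

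\smallskip\noindent\emph{The action on constants.}
Call a function \emph{small} if it has the form
\[
\phi=\sum_{i,j}\tau_i\tau_j\phi_{ij}+\eps\phi_0,
\]
with $\phi_{ij},\phi_0$ supported in $B$ and of $C^2$ norm $\lesssim1$. For such a function, \eqref{e.F1} and \eqref{e.F2} give
\begin{equation}\label{e.small}
\Big|\int\phi\,d(\mu-\lambda)\Big|\lesssim\eps^2.
\end{equation}
We claim that $\rho(x)=\int k_B(x,y)\,d\lambda(y)$ is small. The first term of \eqref{e.kB} is the divergence in $y$ of a field parallel to $L$, so it integrates to zero. In the second term, the normal component of $x-y$ is $\tau(x)$ for $y\in L$, and Lemma \ref{l.plane} applies. The third term is clear.

By \eqref{e.F1}, integrating $k_B$ in one variable against $\mu-\lambda$ gives a function of $C^2$ norm $O(\eps)$. So $T_B1$ and $T_B^*1=\int k_B(x,\cdot)\,d\omega(x)$ are small as well. By antisymmetry $\iint k_B\,d\lambda\,d\lambda=0$, and thus
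\begin{multline}\label{e.mean}
\int T_B1\,d\omega=\iint k_B(x,y)\,d(\omega-\lambda)(x)\,d(\sigma-\lambda)(y)\\
+\int\rho\,d(\omega-\lambda)-\int\rho\,d(\sigma-\lambda)=O(\eps^2).
\end{multline}
We used \eqref{e.F1} twice for the first term, and \eqref{e.small} for the others.

\smallskip\noindent\emph{The action on $f$.}
For $\phi$ supported in $B$ put $\phi^\mu=\phi-b\int\phi\,d\mu/\int b\,d\mu$. If $\phi$ is $1$-Lipschitz, then $\phi^\mu$ is $O(1)$ times a $\mu$-atom. If $\phi$ is small, then $\phi^\mu$ is $O(\eps)$ times a $\mu$-atom. Indeed,
\[
|\tau_i\tau_j(x)-\tau_i\tau_j(x')|\le|x-x'|\big(|\tau(x)|+|\tau(x')|\big).
\]
So $C(|\tau|+\eps)\mathbf 1_{2B}$ serves as majorant and pointwise gradient for $\phi^\mu$, and its norm is $O(\eps)$ by \eqref{e.F2}.

Let $f_B=\int fb\,d\sigma/\int b\,d\sigma$. Then $|f_B|\lesssim[f]^\sigma_B$, and
\begin{equation}\label{e.osc}
\int(f-f_B)\phi\,d\sigma=\int f\phi^\sigma\,d\sigma.
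\end{equation}
Applying \eqref{e.osc} to $k_B(x,\cdot)$ and its derivatives in $x$, we see that $T_B(f-f_B)$ has Lipschitz constant $\lesssim o_B(f)$. Since $T_B1$ is small, $(T_Bf)^\omega$ is $O(M)$ times an $\omega$-atom. We take this function to be $c_Bh_B$. The remainder $s_B$ is $b\int T_Bf\,d\omega/\int b\,d\omega$. By \eqref{e.osc} and \eqref{e.mean},
\[
\Big|\int T_Bf\,d\omega\Big|\le\Big|\int(f-f_B)T_B^*1\,d\sigma\Big|+\Big|f_B\int T_B1\,d\omega\Big|\lesssim\eps M.
\]
This proves \eqref{e.EL}.

Finally, on the support of $\chi_B$, \eqref{e.osc} gives $|\vartheta*((f-f_B)\sigma)|\lesssim o_B(f)$. Since $\vartheta$ is odd, $\vartheta*\lambda$ vanishes on $L$. Hence $|\vartheta*\sigma|\lesssim|\tau|+\eps$ on the support of $\chi_B$, and \eqref{e.EL2} follows from \eqref{e.F2}.
\end{proof}

\section{The Remaining Estimates}

\subsection{Proof of Theorem \ref{t.geom}}\label{s.geomproof}
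We may assume that $f$ has bounded support and $\|f\|_{L^2(\sigma)}=1$, and that $\delta$ is bounded below. Then finitely many balls take part, and only those in $\mathcal B$ contribute. Put $N=\mathcal A+\mathcal E$.

Call $B$ \emph{flat} if $\En(B)<\A(B)$. For such a ball choose $\eps_B$ and $\kappa_B=(\alpha\beta)^{1/2}$ as in Definition \ref{d.flat}. Up to an arbitrarily small total error, which we suppress, $\kappa_B\eps_B^2=\En(B)$. Let $M_B$ be as in the Energy Lemma. As $\kappa_B\lesssim\mathcal A$, \eqref{e.bessel} and \eqref{e.E} give
\begin{equation}\label{e.sum}
\sum_{B\text{ flat}}\kappa_BM_B^2\lesssim N,\qquad\sum_{B\text{ flat}}\kappa_B^2M_B^2\lesssim N^2.
\end{equation}
For the other balls put $c_B=0$ and $s_B=T_Bf$. The size of $k_B$ gives
\[
\int|s_Bg|\,d\omega\lesssim\ell(B)^{-n}\int_B|f|\,d\sigma\int_B|g|\,d\omega\le\En(B)[f]^\sigma_B[g]^\omega_B.
\]
Let $g$ vanish off $F$ and have norm $1$ in $L^2(\omega)$. By \eqref{e.EL}, Cauchy--Schwarz, \eqref{e.sum} and \eqref{e.E},
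\[
\sum_B\int|s_Bg|\,d\omega\lesssim N^{1/2}\Big(\sum_B\En(B)\big([g]^\omega_B\big)^2\Big)^{1/2}\lesssim N.
\]
So $\sum|s_B|$ has norm $\lesssim N$ in $L^2(\omega|_F)$. Also $\sum c_B^2\lesssim N^2$. By \eqref{e.TB} and Lemma \ref{l.atoms}, the $3$-variation of the partial sums of $\sum_{k\le k_0}\psi_k*(f\sigma)$ has norm $\lesssim N$ in $L^2(\omega|_F)$.

Next, for any bumps $\vartheta_k$ at scales $2^k$,
\begin{equation}\label{e.sq}
\sum_{k\le k_0}\|\vartheta_k*(f\sigma)\|_{L^2(\omega)}^2\lesssim N^2.
\end{equation}
To see this, insert the partition $(\chi_B)$. The flat balls are handled by \eqref{e.EL2} and \eqref{e.sum}. Each of the others contributes $\lesssim\A(B)^2([f]^\sigma_B)^2\lesssim\mathcal A\,\En(B)([f]^\sigma_B)^2$.

By \eqref{e.scale} and \eqref{e.sq}, the variation of $T_\delta(f\sigma)$ along dyadic $\delta$ obeys the required bound. As usual (see \cite{JSW}), the full variation is controlled by the dyadic variation and the $\ell^2$ sum of the variations over the intervals $[2^{k-1},2^k]$. The $k$th of these is at most
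\[
\int_{1/2}^1\big|(\partial_tK_{t2^k})*(f\sigma)\big|\,dt.
\]
Since $\partial_tK_{t2^k}$ is a bump at scale $2^k$, one more use of \eqref{e.sq} finishes the proof. \qed

\subsection{Proof of Theorem \ref{t.sub}}
We first note that the variation inequality passes to vague limits $\sigma_i\to\sigma$, $\omega_i\to\omega$ of measures of bounded mass in an open set $O$. Let $f\in C_c(O)$, and restrict $\delta$ to a finite set. The resulting variations of $T_\delta(f\sigma_i)$ are continuous and converge locally uniformly, so the inequality persists in the limit. Density in $L^2(\sigma)$ and monotone convergence remove both restrictions.

By homogeneity let $\|u\|_\infty=\|v\|_\infty=1$. Sufficiently fine mollifications of $(u-1/i)_+$ and $(v-1/i)_+$ are smooth and subharmonic in $B(0,\frac32)$, have disjoint supports there, and converge uniformly to $u$ and $v$. We may therefore assume that Proposition \ref{p.pack} applies. Theorem \ref{t.geom}, used for the Laplacians on $B(0,\frac32)$ and $F=B(0,1)$, bounds $\V^{2^{k_0}}$. Because $\zeta$ is monotone, the variation over $\delta\ge2^{k_0}$ is pointwise $\lesssim\int|f|\,d\sigma$. This suffices, as $\sigma$ and $\omega$ have mass $\lesssim1$. \qed

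\subsection{Proof of Theorem \ref{t.main}}
Exhaust $\Omega^\pm$ by bounded smooth subdomains. Their harmonic measures converge vaguely to $\omega^\pm$. So we may assume that $\Omega^\pm$ are bounded and smooth, with disjoint closures, and by scaling that $R=1$. The Green functions $G^\pm$ with poles $p^\pm$, extended by zero, are continuous and subharmonic away from the poles, where $\Delta G^\pm=\omega^\pm$.

Choose balls $D$ of radius $\frac1{10}$, with bounded overlap, such that the balls $\frac12D$ cover $\R^d$. On $\frac12D$, the function $\V^{1/20}(f\omega^+)$ depends only on $f\mathbf 1_D$. So only those $D$ that meet both boundaries matter. For them $\dist(2D,p^\pm)\ge\frac12$, and we claim that $G^\pm\lesssim1$ on $2D$.

If $d\ge3$, compare with the fundamental solution. Let $d=2$ and $y\in2D\cap\Omega^+$. The continuum $\Gamma=\overline{\Omega^-}$ contains points $z_1,z_2$ with $|z_1-y|\le\frac3{10}$ and $|z_1-z_2|=1$. The map $m(z)=(z-z_1)/(z-z_2)$ takes the component of $\widehat{\mathbb C}\setminus\Gamma$ containing $\Omega^+$ to a simply connected domain omitting $0$ and $\infty$. We have $|m(y)|\le1$ and $|m(y)-m(p^+)|\gtrsim1$. By Koebe's theorem the hyperbolic distance between these two points is $\gtrsim1$. So the Green function of that component, and hence $G^+(y)$, is $\lesssim1$. The same holds for $G^-$.

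Apply Theorem \ref{t.sub}, rescaled, in each such $D$, and sum the squares. The variation over $\delta\ge\frac1{20}$ is pointwise $\lesssim\int|f|\,d\omega^+\le\|f\|_{L^2(\omega^+)}$. \qed

\section{Consequences and Counterexamples}\label{s.examples}

\subsection{Conformal maps and the geometric mean}

\begin{corollary}
Let $\Phi_+,\Phi_-$ be univalent functions in the unit disc with disjoint images, and let $K$ be an odd kernel of dimension $1$ in the plane. The operators with kernels $K_\delta(\Phi_-(z)-\Phi_+(w))$ have norm $\lesssim\max_\pm|\Phi_\pm'(0)|^{-1}$ on $L^2(\mathbb T)$, uniformly in $\delta$.
\end{corollary}

\begin{proof}
The boundary values of $\Phi_\pm$ push normalized arclength to the harmonic measures with poles $\Phi_\pm(0)$, and pushing forward does not increase the $L^2$ norm of a density. By Koebe's theorem $R\ge\frac14\min|\Phi_\pm'(0)|$.
\end{proof}

\begin{corollary}
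In the setting of Theorem \ref{t.main}, let $\mu=(\omega^+\omega^-)^{1/2}$ and $h=d\mu/d\omega^+$. For $-1\le t\le1$, the operators $f\mapsto T_\delta(f\mu)$ have norm $\lesssim R^{1-d}$ on $L^2(h^t\mu)$.
\end{corollary}

\begin{proof}
We have $f\mu=fh\,\omega^+$, $\|fh\|_{L^2(\omega^+)}=\|f\|_{L^2(h\mu)}$ and $h\mu\le\omega^-$. This gives the case $t=1$. Exchanging the domains gives $t=-1$. Stein--Weiss interpolation with change of measure gives the rest.
\end{proof}

\subsection{The hypotheses cannot be relaxed}

\begin{proposition}
Let $d\ge2$.
\begin{enumerate}
\item Let $K$ be smooth away from $0$ and homogeneous of degree $1-d$. If \eqref{e.two} holds for the harmonic measures of every pair of complementary half-spaces, then $K$ is odd.
\item Let $K(x)=x/|x|^d$ and $1<p<\infty$, $p\ne2$. There are complementary wedges for which the $T_\delta$ are not uniformly bounded from $L^p(\omega^+)$ to $L^p(\omega^-)$. There is also a wedge for which they are not uniformly bounded on $L^2(\omega^+)$.
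\end{enumerate}
\end{proposition}

\begin{proof}
(1) On a hyperplane $L$ through $0$, both measures have smooth positive densities. Choose $f$ with $f\omega^+=\phi\lambda_L$, where $\phi\in C_c^\infty$. On $L$,
\[
T_\delta(f\omega^+)=\phi\,\log(1/\delta)\int_{S\cap L}K+O(1),\qquad\delta\to0.
\]
So $K$ has integral zero over every great subsphere. The Funk transform is injective on even functions, so the even part of $K$ vanishes.

(2) Let $\Omega^+$ be the product of a planar sector of opening $\theta$ with $\R^{d-2}$, and let $\Omega^-$ be its exterior. Put $\gamma_+=\pi/\theta$ and $\gamma_-=\pi/(2\pi-\theta)$. By the boundary Harnack principle, near the origin the density of $\omega^\pm$ is comparable to the distance to the edge raised to the power $\gamma_\pm-1$.

On one face take the cubes $Q=[r,2r]\times[0,r]^{d-2}$ and $Q'=[3r,4r]\times[0,r]^{d-2}$. For $\delta<r$ we have $|T_\delta(\mathbf 1_Q\omega^+)|\gtrsim r^{\gamma_+-1}$ on $Q'$. Letting $r\to0$, we see that the $L^p$ inequality forces
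\[
\gamma_+/p'+\gamma_-/p\ge1.
\]
The only constraint on the positive numbers $\gamma_\pm$ is $1/\gamma_++1/\gamma_-=2$. So the minimum of the left side is $\frac12\big(p^{-1/2}+(p')^{-1/2}\big)^2$, which is less than $1$ unless $p=2$. The same test shows that boundedness on $L^2(\omega^+)$ forces $\gamma_+\ge1$, which fails when $\theta>\pi$.
\end{proof}

\end{document}
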